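\documentclass[12pt]{article}
\usepackage{amssymb, amsfonts, amsmath, amsthm}

\numberwithin{equation}{section}

\newcommand{\C}{\mathbb{C}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\B}{\mathcal{B}}
\newcommand{\Cl}{\mathcal{C}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\W}{\mathcal{W}}
\newcommand{\Wa}{\mathcal{W}_{aff}}
\newcommand{\mO}{\mathcal{O}}
\newcommand{\Oq}{\mathcal{O}_q}
\newcommand{\OA}{\mathcal{O}_{\mathcal{A}}}
\newcommand{\Zl}{\mathcal{Z}^{(l)}}
\newcommand{\Zm}{\mathcal{Z}^{-}}
\newcommand{\ZHC}{\mathcal{Z}^{HC}}
\newcommand{\m}{\mathfrak{m}}
\newcommand{\dd}{\mathbf{d}}
\newcommand{\mood}{\text{-}\mathrm{mod}}
\newcommand{\ad}{\operatorname{ad}}
\newcommand{\End}{\operatorname{End}}
\newcommand{\Dist}{\operatorname{Dist}}
\newcommand{\codim}{\operatorname{codim}}
\newcommand{\ch}{\operatorname{ch}}
\newcommand{\Fr}{\operatorname{Fr}}

\theoremstyle{plain}
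\newtheorem*{Thm*}{Theorem}
\newtheorem{Thm}{Theorem}[section]
\newtheorem{Prop}[Thm]{Proposition}
\newtheorem{Lem}[Thm]{Lemma}
\theoremstyle{remark}
\newtheorem{Rem}[Thm]{Remark}

\begin{document}
\title{A short proof of the\\ De Concini-Kac-Procesi conjecture}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
By reducing annihilators modulo the primes dividing $l$, we give a short
proof of the De Concini-Kac-Procesi conjecture at an $l$-th root of unity
(Theorem \ref{conj}):
\begin{Thm*}
If $l$ is odd and good, then $l^{\codim_\B\B_\chi}$ divides $\dim M$ for
every $\chi$ and every $M\in U_q\mood^\chi$.
\end{Thm*}
We also obtain Kremnizer's dimension polynomials without localization.
\end{abstract}

\section{Introduction}
Our aim is a short proof of the following statement, conjectured by
De Concini, Kac and Procesi \cite{CKP,CP} (Theorem \ref{conj}):

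\begin{Thm*}
If $l$ is odd and good, then $l^{\codim_\B\B_\chi}$ divides $\dim M$ for
every $\chi$ and every $M\in U_q\mood^\chi$.
\end{Thm*}

For simple $M$ we write $\End M$ as the quotient of the quantized function
algebra by an ad-invariant right ideal. Let $r$ be the exact power of a
prime $p$ in $l$. Modulo $p$, this quotient becomes a sheaf of length
$(\dim M)^2$ on $G$, and conjugation by the kernel of the $r$-th power
Frobenius map lifts to it. Commutative algebra then shows that its length
is divisible by $r^{\dim\Cl}$, where $\Cl$ is the conjugacy class attached
to $\chi$. It remains to take a square root.

Kremnizer \cite{Kr} treats the case where $\Cl$ is unipotent and $l$ is a
prime greater than the Coxeter number; such $l$ are good. He deduces it
from the next result (Theorem \ref{poly}). We do not need this result for
the conjecture, but the last section proves it independently, by computing
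the leading term of one Hilbert series in two ways.

\begin{Thm*}
Let $\chi$ be unipotent, $\lambda\in P$ regular and
$M\in U_q\mood^{\lambda,\chi}$. On the closed alcove of $\lambda$,
$$\dim T_\lambda^\mu M=\dd_M(\mu)=l^{\dim\B}\,\dd^0_M\Big(\frac{\mu+\rho}{l}\Big),$$
where $\dd_M,\dd_M^0\in\frac1R\ZZ[P^*]$ have degree at most $\dim\B_\chi$
and take integer values on $P$.
\end{Thm*}

The proof in \cite{Kr} is modelled on \cite{BMR}. It rests on derived
localization and Azumaya splitting on the quantum flag variety \cite{BK}
(see also \cite{Ta}). Sevostyanov's monograph \cite{Se} treats all
classes, under conditions on $l$, by means of transversal slices,
q-W-algebras and Zhelobenko operators. None of this is used here, and
neither is Premet's theorem for modular Lie algebras.

Several ideas are borrowed. Degenerating the annihilator of a module and
then taking a square root is the method of Premet and Skryabin \cite{PS}
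for the Kac-Weisfeiler conjecture (see also \cite{Ti}), and Lemma
\ref{free} is a higher order variant of their freeness results. Reduction
modulo $p$ was applied to the present conjecture by Cantarini \cite{Ca},
in type $A$ with $l=p$. The last section adapts Joseph's treatment of
Goldie rank polynomials and orbital varieties \cite{Jo1,Jo2}; for related
work on modular dimension polynomials see \cite{BL}.

\section{Quantum groups}
\subsection{Conventions}
Throughout, $q\in\C$ is a primitive root of unity of odd order $l>1$, and
$3\nmid l$ if there is a component of type $G_2$. We call $l$ \emph{good}
if no bad prime divides it. This is a further condition only for
components of type $E$ or $F$, where it asks that $3\nmid l$, and for
$E_8$ also that $5\nmid l$.

\subsection{Root data}
Let $G$ be a simply connected semisimple Chevalley group with big cell
$N^-TN^+$, adjoint group $G_{ad}\supset T_{ad}$, Weyl group $\W$, weight
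lattice $P$, root lattice $Q$ and simple roots $\Pi$. The invariant form
has $\langle\alpha,\alpha\rangle=2$ for short roots. We write
$\omega_\alpha$ and $\check\omega_\alpha$ for the fundamental weights and
coweights, $\rho=\sum\omega_\alpha$, and
$x_\beta(t)=\sum_a t^ae_\beta^{(a)}$ for the root subgroups. We fix a
$|P/Q|$-th root of $q$, so that each $\mu\in P$ gives a character
$q^\mu=q^{\langle\mu,\cdot\rangle}$ of $P$.

Let $\B$ be the flag variety and $\B_g$ the fixed locus of $g\in G(\C)$.
If $\Cl$ is the class of $g$, then by Steinberg's dimension formulas
\cite[Ch.~6]{Hu}
\begin{equation}\label{steinberg}
\codim_\B\B_g=\tfrac12\dim\Cl,
\end{equation}
and for unipotent $g$ this number also equals $\dim(\Cl\cap N^+)$.

\subsection{The algebra $U_q$ and its centers}
Let $U_q$ be the simply connected De Concini-Kac algebra, with generators
$E_\alpha,F_\alpha,K_\mu$ ($\alpha\in\Pi$, $\mu\in P$) and coproduct
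$$\Delta E_\alpha=E_\alpha\otimes1+K_\alpha\otimes E_\alpha,\qquad
\Delta F_\alpha=F_\alpha\otimes K_\alpha^{-1}+1\otimes F_\alpha .$$
Put $q_\alpha=q^{\langle\alpha,\alpha\rangle/2}$ and
$\ad(u)v=u_1vS(u_2)$. Let $\ZHC$ be the Harish-Chandra center. The
$l$-center $\Zl$ is the central Hopf subalgebra generated by the $K_\mu^l$
and the $E_\beta^l,F_\beta^l$, $\beta>0$; the algebra $U_q$ is a free
$\Zl$-module of finite rank. For a character $\chi$ of $\Zl$ let
$U_{q,\chi}$ be the fiber of $U_q$, and $U_q\mood^\chi$ the category of
finite dimensional modules with generalized character $\chi$. A \emph{sign
twist} is the operation $M\mapsto M\otimes\C_\sigma$, where $K_\mu$ acts
on $\C_\sigma$ through a character $\sigma:P\to\{\pm1\}$. It does not
change the action of $\ZHC$.

The conjecture is formulated in terms of the following result.

\begin{Prop}[\cite{CKP,CP}]\label{coadjoint}
There is a map $\chi\mapsto g_\chi$ from $\operatorname{Spec}\Zl$ onto the
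big cell of $G(\C)$ whose fibers are the orbits of the sign twists. If
$g_\chi$ and $g_{\chi'}$ are conjugate, then $\chi'$ is obtained from
$\chi$ by a sign twist and finitely many quantum coadjoint flows. These
flows are holomorphic one-parameter groups of automorphisms of the bundle
of algebras $(U_{q,\chi})_\chi$; they fix $\ZHC$ and preserve the class of
$g_\chi$. In particular $U_{q,\chi}\cong U_{q,\chi'}$.
\end{Prop}

We put $\B_\chi=\B_{g_\chi}$, and call $\chi$ unipotent if $g_\chi$ is.

\subsection{Integral forms and Frobenius maps}
For a commutative $\ZZ[q]$-algebra $A$ let $\mO_A$ be Lusztig's quantized
function algebra \cite{Lu2}, and let $\Oq=\mO_\C$. It is free over $A$,
commutes with base change, and is spanned by matrix coefficients of
integrable modules for the divided power algebra $U_A^{res}$. An element
$u\in U_A^{res}$ acts on it in three ways, sending $f$ to
\begin{equation}\label{actions}
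f(\,\cdot\,u),\qquad f(S(u)\,\cdot\,),\qquad f(S(u_1)\,\cdot\,u_2).
\end{equation}
These are right translation, left translation and the adjoint action. The
group $G$ acts on $A[G]$ in the same three ways. We grade both $\mO_A$ and
$A[G]$ by $Q$, using the weights of the adjoint action. Dropping the index
$\alpha$ from the generators, we have
\begin{equation}\label{coproduct}
\begin{split}
\Delta E^{(a)}&=\sum_{i+j=a}q_\alpha^{ij}\,E^{(i)}K^j\otimes E^{(j)},\\
\Delta F^{(a)}&=\sum_{i+j=a}q_\alpha^{-ij}\,F^{(i)}\otimes K^{-i}F^{(j)}.
\end{split}
\end{equation}

Suppose that $n\mid l$ and that the image of $q$ in $A$ is a root of the
$n$-th cyclotomic polynomial. Lusztig's Frobenius homomorphism \cite{Lu1}
turns a $G$-module $V$ into a $U_A^{res}$-module $V^{[n]}$. The weights are
multiplied by $n$, and $E_\alpha^{(a)}$, $F_\alpha^{(a)}$ act by
$e_{\alpha}^{(a/n)}$, $e_{-\alpha}^{(a/n)}$, or by zero if $n\nmid a$. On
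matrix coefficients this gives an algebra map $\Fr_n:A[G]\to\mO_A$. For
$\alpha\in\Pi$ put
$$x^{[n]}_\alpha(t)=\sum_at^aE_\alpha^{(na)},\qquad
x^{[n]}_{-\alpha}(t)=\sum_at^aF_\alpha^{(na)}.$$

\begin{Lem}\label{leibniz}
The image of $\Fr_n$ is central. For each of the actions \eqref{actions},
$$x^{[n]}_{\pm\alpha}(t)\big(f\cdot\Fr_nz\big)
=\big(x^{[n]}_{\pm\alpha}(t)f\big)\cdot\Fr_n\big(x_{\pm\alpha}(t)z\big),
\qquad f\in\mO_A,\ z\in A[G].$$
\end{Lem}
\begin{proof}
Let $V'$ be integrable. We have $K^n=1$ on $V'$ and $K=1$ on $V^{[n]}$. So
by \eqref{coproduct}, $E^{(a)}$ acts on $V'\otimes V^{[n]}$ by
$\sum_jE^{(a-nj)}\otimes e^{(j)}$ and on $V^{[n]}\otimes V'$ by the flipped
operator, and likewise for $F^{(a)}$. Thus the flip is an isomorphism of
modules, which gives centrality, and $x^{[n]}_{\pm\alpha}(t)$ acts on
$V'\otimes V^{[n]}$ by $x^{[n]}_{\pm\alpha}(t)\otimes x_{\pm\alpha}(t)$.
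The actions \eqref{actions} on the matrix coefficients of a module $V''$
come from acting on one or both factors of $V''^*\otimes V''$. Take
$V''=V'\otimes V^{[n]}$ and use flips to move the Frobenius factors to the
right.
\end{proof}

For $g\in G(\C)$ let $\m_g\subset\Oq$ be the ideal generated by the
elements $\Fr_lz-z(g)$. The quotient $\Oq/\m_1$ is the dual of the small
quantum group $\mathfrak u_q$, the finite dimensional algebra generated by
the operators $E_\alpha,F_\alpha,K_\alpha$ on integrable modules
(\cite{CL}, \cite[III.7]{BG}).

\subsection{The map from $\Oq$ to $U_q$}
Let $\mathcal R$ be the universal $R$-matrix. For $f\in\Oq$ put
$$\phi^+(f)=(f\otimes1)(\mathcal R),\qquad
\phi^-(f)=(f\otimes1)(\mathcal R_{21}),\qquad
\kappa(f)=\phi^-(f_1)\phi^+(f_2).$$
These are elements of $U_q$, because the divided powers in $\mathcal R$
can be placed in the factor on which $f$ is evaluated. The following
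properties are standard; see \cite{JL}, \cite{CL}, \cite[\S2]{BR}, and
also \cite{LTV}.

\begin{Prop}\label{kappa}
$i)$ $\kappa(ff')=\phi^-(f'_1)\,\kappa(f)\,\phi^+(f'_2)$.

\noindent $ii)$ $\kappa$ commutes with the adjoint actions of $U_q$.

\noindent $iii)$ The image of $\kappa$ is a subalgebra which contains
$K_{-2\mu}$ for all dominant $\mu$.

\noindent $iv)$ For $z\in\C[G]$ the element $\kappa(\Fr_lz)$ lies in $\Zl$,
and its value at $\chi$ is $z(g_\chi)$.
\end{Prop}

\section{Conjugacy classes and Frobenius kernels}\label{charp}
In this section $p$ is an odd good prime and $r$ is a power of $p$. Fix a
valuation ring $\A$ of $\C$ whose residue field $k$ has characteristic
$p$. Then $k$ is algebraically closed and $q\in\A$. A bar denotes
reduction to $k$.

\subsection{Reduction of a class}
\begin{Lem}\label{reduction}
Let $\Cl\subset G(\C)$ be the class of an element whose semisimple part $s$
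lies in $T(\A)$. There is $g\in\Cl\cap G(\A)$, in the big cell of $G(\C)$,
such that the $G_{ad}$-orbit of $\bar g$ is separable and has dimension
$\dim\Cl$.
\end{Lem}
\begin{proof}
Every $G_{ad}$-orbit in $G_k$ is separable. For a factor of type $A$ this
holds because centralizers in $GL_n$ are open in vector spaces, hence
smooth. For the other factors $p$ is very good, and it is Richardson's
theorem (see \cite{BMRT}).

Embed $G$ in some $SL_n$ over $\ZZ$. If an irreducible closed subvariety of
a complex affine space has an $\A$-point, the reductions of its
$\A$-points form a closed set of the same dimension \cite[II.8]{Mu}. Apply
this to the closure of $\Cl$, which contains $s$. The resulting subset of
$G(k)$ is stable under conjugation and has constant characteristic
polynomial, so it is a finite union of classes \cite[Ch.~3]{Hu}. Hence the
closure of $\Cl$ has an $\A$-point $g$ such that the class of $\bar g$ has
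dimension $\dim\Cl$. The differential of the orbit map has rank $\dim\Cl$
for $\bar g$, so it has at least this rank for $g$. Therefore $g\in\Cl$.
Finally $G(\A)$ is Zariski dense, so a $G(\A)$-conjugate of $g$ lies in the
big cell.
\end{proof}

\subsection{Modules with infinitesimal symmetry}
For a smooth affine group $H$ over $k$ let $H_{(r)}$ be the kernel of the
$r$-th power Frobenius map. Put $k_r=k[t]/(t^r)$. A \emph{curve} is an
element $\gamma\in H(k_r)$ with $\gamma(0)=1$. It can be written as
$\sum_{a<r}t^a\gamma_a$ with $\gamma_a\in\Dist H_{(r)}$. We say that a set
of curves \emph{generates} if their coefficients generate the algebra
$\Dist H_{(r)}$.

\begin{Lem}\label{generate}
Let $H$ be $G_{ad}$, or any group with subgroups $N^-$, $T_{ad}$, $N^+$
whose product map to $H$ is an open immersion. Then the curves
$x_{\pm\alpha}(t)$ and $\check\omega_\alpha(1+t)$, $\alpha\in\Pi$,
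generate.
\end{Lem}
\begin{proof}
It is enough to treat the three subgroups, and the torus is clear. For
$N^\pm$ we must obtain all $e_\beta^{(a)}$ with $a<r$. Use induction on
$a$, and for fixed $a$ on the height. If $\beta=\beta'+\beta''$, then by
Chevalley's formula the coefficient of $s^at^a$ in the commutator of
$x_{\beta'}(s)$ and $x_{\beta''}(t)$ is $c^ae_\beta^{(a)}$ plus products
of divided powers with exponents less than $a$. Here $c$ is $\pm1$, $\pm2$
or, in type $G_2$, $\pm3$, so $c\neq0$ in $k$.
\end{proof}

Let $H$ act on the variety $G_k$, and let $\F$ be a $k[G]$-module. A
\emph{lift} of a curve $\gamma$ to $\F$ is a $k_r$-linear operator $D$ on
$\F\otimes k_r$, equal to $1$ modulo $t$, such that $D(zf)=\gamma(z)D(f)$
for $z\in k[G]$, $f\in\F$. No relations between the lifts of different
curves are required.

\begin{Lem}\label{free}
Let $\F$ be finite dimensional and supported at a point $x$ whose
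$H$-orbit is separable of dimension $d$. If all curves in a generating set
lift to $\F$, then $r^d$ divides $\dim\F$.
\end{Lem}
\begin{proof}
Let $\mathfrak n$ be the maximal ideal of $x$, and let $\mathfrak a$ be the
kernel of the map $k[G]\to k[H_{(r)}]$ given by the orbit map. Then
$\mathfrak a$ is the largest $\Dist H_{(r)}$-stable subspace of
$\mathfrak n$. By separability, local coordinates $y_1,\dots,y_d$ on the
orbit at $x$ pull back to part of a coordinate system on $H$. So
$k[G]/\mathfrak a=k[y_1,\dots,y_d]/(y_1^r,\dots,y_d^r)$ has dimension
$r^d$.

Choose generators $f_i$ of $\F$ which give a basis of $\F/\mathfrak n\F$.
Let $\mathfrak b\subset\mathfrak n$ be the ideal generated by the
coefficients $z_i$ of all relations $\sum z_if_i=0$. Let $D$ lift
$\gamma$, and write $Df_i=\sum_ja_{ji}f_j$ with a matrix $(a_{ji})$ equal
to $1$ modulo $t$. Applying $D$ to a relation gives
$$\sum_ia_{ji}\gamma(z_i)\in\mathfrak b\otimes k_r\quad\text{for all }j.$$
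The matrix is invertible, so $\gamma(z_i)\in\mathfrak b\otimes k_r$. Thus
$\mathfrak b$ is stable under $\Dist H_{(r)}$, and
$\mathfrak b\subset\mathfrak a$. This says that $\F/\mathfrak a\F$ is free
over $k[G]/\mathfrak a$. The lifts preserve $\mathfrak a\F$, which is
smaller than $\F$ unless $\F=0$, and we conclude by induction.
\end{proof}

\section{Dimensions of $U_{q,\chi}$-modules}
\begin{Thm}\label{conj}
Let $l$ be good. For every $\chi$ and every $M\in U_q\mood^\chi$, the
number $l^{\codim_\B\B_\chi}$ divides $\dim M$.
\end{Thm}

Passing to composition factors, we may assume that $M$ is a simple
$U_{q,\chi}$-module. Put $J=\{f\in\Oq:\kappa(f)M=0\}$.

\begin{Lem}\label{ideal}
$J$ is a right ideal of codimension $(\dim M)^2$ containing $\m_{g_\chi}$.
It is graded by $Q/lQ$, and stable under the adjoint action of
$E_\alpha^{(a)}$ and $F_\alpha^{(a)}$ for $a<l$.
\end{Lem}
\begin{proof}
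By Proposition \ref{kappa}, $J$ is an $\ad U_q$-stable right ideal
containing $\m_{g_\chi}$. For $a<l$ the divided powers are scalar
multiples of ordinary powers. The grading by $Q/lQ$ is the eigenspace
decomposition for the operators $\ad K_\mu$, $\mu\in P$.

The image of $\kappa(\Oq)$ in $\End M$ is an ad-stable subalgebra
containing the $K_{-2\omega_\alpha}$. Since $l$ is odd and each $K_\mu^l$
acts by a nonzero scalar, it contains all $K_\mu$. For
$\omega=\omega_\alpha$ we have
$$\ad(E_\alpha)K_\omega=(1-q_\alpha)E_\alpha K_\omega,\qquad
\ad(F_\alpha)K_\omega=(1-q_\alpha^{-1})F_\alpha K_{\omega+\alpha},$$
so it also contains $E_\alpha$ and $F_\alpha$. By Burnside's theorem it is
all of $\End M$.
\end{proof}

\begin{Lem}\label{finite}
Let $\A$ be as in Section \ref{charp} and $g\in G(\A)$. The image of $\OA$
in $\Oq/\m_g$ is a finitely generated $\A$-module.
\end{Lem}
\begin{proof}
Elements of $\mO_{\ZZ[q]}$ take values in $\ZZ[q]$ on a monomial basis of
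$\mathfrak u_q$. So their image in $\Oq/\m_1=\mathfrak u_q^*$ is finitely
generated over $\ZZ[q]$, which settles the case $g=1$. For $t\in\A$, right
translation by $x^{[l]}_{\pm\alpha}(t)$ is a locally unipotent, hence
invertible, operator on $\OA$. By Lemma \ref{leibniz} it carries $\m_g$
onto $\m_{gx_{\pm\alpha}(-t)}$. The elements $x_{\pm\alpha}(t)$ generate
$G(\A)$, as $G$ is simply connected and $\A$ is local.
\end{proof}

\subsection{Proof of the theorem for unipotent $\chi$}\label{mainproof}
Let $\Cl$ be the class of $g_\chi$. Fix a prime $p\mid l$, write $l=rm$
with $r$ a power of $p$ and $p\nmid m$, and choose $\A$ as in Section
\ref{charp}. By \eqref{steinberg} it suffices to prove that
\begin{equation}\label{goal}
r^{\dim\Cl}\ \text{ divides }\ (\dim M)^2.
\end{equation}
By Proposition \ref{coadjoint} we may assume that $g_\chi$ is the element
$g$ of Lemma \ref{reduction}. The $\A$-module $\OA/(J\cap\OA)$ is torsion
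free, and finitely generated by Lemma \ref{finite}, so it is free. Its
reduction $\F$ is therefore a quotient of $\mO_k$ by a right ideal, and
$\dim_k\F=(\dim M)^2$.

Since $\bar q$ has order $m$, the map $\Fr_m$ makes $\F$ a $k[G]$-module.
For a $G$-module $V$ over $\mathbb F_p$, the module $V^{[l]}$ is obtained by
taking the usual $r$-th power Frobenius twist and then applying $[m]$.
Hence $\Fr_lz=\Fr_m(z^r)$ for $z\in\mathbb F_p[G]$, and $z^r$ acts on $\F$
by $z(\bar g)$. So $\F$ is supported at the point $x$ obtained from
$\bar g$ by the automorphism $a\mapsto a^{1/r}$ of $k$. Like the orbit of
$\bar g$, the $G_{ad}$-orbit of $x$ is separable of dimension $\dim\Cl$.

Modulo $t^r$, the series $x^{[m]}_{\pm\alpha}(t)$ involves only divided
powers with exponent less than $l$. By Lemma \ref{ideal} its adjoint action
descends to $\F\otimes k_r$, and by Lemma \ref{leibniz} it lifts the curve
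$x_{\pm\alpha}(t)$. Next, $\F$ is graded by $Q/lQ$, the map $\Fr_m$
multiplies degrees by $m$, and $(1+t)^r=1$ in $k_r$. So if
$mm'\equiv1\pmod r$, multiplication by
$(1+t)^{m'\langle\beta,\check\omega_\alpha\rangle}$ in degree $\beta$ lifts
the curve $\check\omega_\alpha(1+t)$. Lemmas \ref{generate} and \ref{free}
now give \eqref{goal}. \hfill$\Box$

\subsection{Proof of the theorem for arbitrary $\chi$}
The argument above applies whenever the semisimple part $s\in T$ of an
element of $\Cl$ lies in $T(\A)$. In general we first translate by an
element of $T$.

Using $\W$, arrange that $\alpha(s)^{-1}\in\A$ for all $\alpha\in\Pi$. Let
$I$ be the set of $\alpha\in\Pi$ for which $\alpha(s)$ is a unit. Let $L$
be the corresponding Levi subgroup, $L'$ its derived group, and
$N_I^\pm\subset N^\pm$ the unipotent radicals of the two parabolics. The
centralizer of $s$ lies in $L$. So our element can be written as $c^lg$
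with $c$ central in $L$ and $g\in L'$, and
\begin{equation}\label{levi}
\dim\Cl=2\dim N_I^++\dim\Cl',
\end{equation}
where $\Cl'$ is the class of $g$ in $L'$. The roots of $L'$ take unit values
on the semisimple part $c^{-l}s$ of $g$, so $c^{-l}s\in T(\A)$. It follows
that $\alpha(c)^{-1}$ lies in the maximal ideal of $\A$ for
$\alpha\in\Pi\setminus I$, and that we may choose $g\in\Cl'$ by Lemma
\ref{reduction} applied to $L'$.

Take $g_\chi=c^lg$, and replace $J$ by its image under the algebra
automorphism $f\mapsto f(c\,\cdot\,)$ of $\Oq$. The new $J$ is a
$Q/lQ$-graded right ideal containing $\m_g$, so we can form $\F$ and $x$ as
before. It is stable under the operators
$$f\mapsto f\big(c^{-1}S(u_1)c\,\cdot\,u_2\big),\qquad
u=E_\alpha^{(ma)}\ \text{ or }\ u=\alpha(c)^{-ma}F_\alpha^{(ma)},\quad a<r.$$
For $\alpha\in I$ these are the adjoint operators used above. For
$\alpha\notin I$, \eqref{coproduct} shows that they preserve $\OA$ and that
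only one term survives over $k$. They become right translation by
$E_\alpha^{(ma)}$ and left translation by $F_\alpha^{(ma)}$ respectively.

Accordingly, let $L_{ad}$ be the image of $L$ in $G_{ad}$, and let
$H=(N_I^-\times N_I^+)\rtimes L_{ad}$ act on $G_k$, the three factors
acting by left translation, right translation and conjugation. (This is
the degeneration of the diagonal subgroup known from the wonderful
compactification.) As in \ref{mainproof}, the curves of Lemma
\ref{generate} in $H$ lift to $\F$. The product map
$N_I^-\times L\times N_I^+\to G$ is an open immersion, so the $H$-orbit of
$x\in L'(k)$ is separable, and by \eqref{levi} it has dimension $\dim\Cl$.
Lemma \ref{free} gives \eqref{goal}. \hfill$\Box$

\begin{Rem}
If $l$ is not good, the proof still gives the predicted power of every
good prime. We make no claim at the bad primes, where orbits can be
inseparable.
\end{Rem}

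\section{Dimensions of translated modules}
This section depends only on Section 2, and $l$ need not be good. Put
$b=\dim\B$ and $R=\prod_{\beta>0}\langle\rho,\check\beta\rangle$, and let
$\ZZ[P^*]$ be the ring of integer polynomials in the simple coroots. Let
$\Wa=\W\ltimes lQ$ act on $P$ by the dot action.

Each $\mu\in P$ defines a character of $\ZHC$. By the Harish-Chandra
isomorphism \cite{CK}, a highest weight vector of weight $\psi:P\to\C^*$
has this character if and only if $\psi^2=q^{2(w\bullet\mu)}$ for some
$w\in\W$. In particular, two weights in one coset of $Q$ define the same
character if and only if they are conjugate under $\Wa$. We write
$[\ ]_\mu$ for the generalized eigenspace, and $U_q\mood^{\lambda,\chi}$ for
the modules $M\in U_q\mood^\chi$ with $M=[M]_\lambda$. The translation
functor is $T_\lambda^\mu M=[V_{\mu-\lambda}\otimes M]_\mu$, where
$V_{\mu-\lambda}$ is the Weyl module with extremal weight $\mu-\lambda$.

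The elements $E_\beta^l,F_\beta^l,K_\beta^{\pm l}$ generate a Hopf
subalgebra which acts on a Weyl module $V$ by the counit. So they act on
$V\otimes M$ through the second factor, and tensoring with $V$ changes
$g_\chi$ only by a fixed central element of $G$.

\begin{Thm}\label{poly}
Let $\chi$ be unipotent, $\lambda\in P$ regular and
$M\in U_q\mood^{\lambda,\chi}$. There are polynomials
$\dd_M,\dd^0_M\in\frac1R\ZZ[P^*]$ of degree at most $\dim\B_\chi$, integer
valued on $P$, such that $\dd_M(\mu)=l^b\,\dd_M^0(\frac{\mu+\rho}l)$ and
$$\dim T_\lambda^\mu M=\dd_M(\mu)$$
for all $\mu\in P$ in the closure of the alcove of $\lambda$.
\end{Thm}

\begin{Rem}\label{move}
By additivity we may assume that $M$ is simple. We may also move $M$ as in
Proposition \ref{coadjoint}. Indeed, sign twists commute with translation.
A flow gives a continuous family $M_t$ over one conjugacy class. The
characters of $\ZHC$ on $V\otimes M_t$ then lie in a fixed finite set, so
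their multiplicities do not depend on $t$.
\end{Rem}

One has $g_\chi\in N^+$ exactly when all $\chi(E_\beta^l)=0$ and all
$\chi(K_\mu^{2l})=1$, and the $\chi(F_\beta^l)$ are then homogeneous
coordinates on $N^+$ for the action of $T$ \cite{CKP}. Move $M$ to such a
$\chi$. It then has a highest weight vector, whose weight after a sign
twist is some $q^{w\bullet\lambda}$. Thus $M$ is a module over
$$U'=U_q/(E_\beta^l,\ K_\mu^l-q^{l\langle\lambda,\mu\rangle}).$$
This algebra is $Q$-graded and finite over $\Zm=\C[F_\beta^l]=\C[N^+]$. We
remain free to place $g_\chi$ at any point of $\Cl\cap N^+$, where $\Cl$ is
its class. Let $Y$ be the closure of a component of $\Cl\cap N^+$ of
maximal dimension. It is $T$-stable, and $\dim Y=b-\dim\B_\chi$ by
\eqref{steinberg}.

By a \emph{graded module} we mean a finitely generated $U_q$-module $X$,
killed by the $E_\beta^l$, with a compatible grading by a coset of $Q$ in
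$P$ such that $X_\nu$ has weight $q^\nu$.

\begin{Lem}\label{spread}
Let $g_\chi$ be a general point of $Y$. There are a graded module $X$, with
degrees in $\lambda+Q$ and central character $\lambda$, and a constant
$c>0$, such that for every composition $\Phi$ of translation functors,
$\Phi X$ is a finitely generated $\C[Y]$-module of rank $c\dim\Phi M$.
\end{Lem}
\begin{proof}
The algebra $U'\otimes_{\Zm}\C[Y]$ has finitely many minimal primes, and
they are graded because $T$ is connected. Each of the corresponding
quotients is either supported on a proper closed subset of $Y$, or has a
simple algebra as its generic fiber. So over a dense affine open set
$Y^\circ$ each quotient is zero or Azumaya over its center. Take
$g_\chi\in Y^\circ$, and let $X$ be one of the quotients through which the
action on $M$ factors. The center $C$ of $X|_{Y^\circ}$ is a domain, finite
over $\C[Y^\circ]$. The algebra $\ZHC$ maps to the degree zero part of the
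center of $X$, which is a finite dimensional domain. So it acts by scalars,
namely by $\lambda$.

The module $\Phi X$ is a natural direct summand of $V\otimes X$, for a
tensor product $V$ of Weyl modules. Over $Y^\circ$ it is therefore
projective over $C$. Its fiber at the point defined by $M$ is
$\Phi(\End M)=(\Phi M)^{\oplus\dim M}$. This gives the rank, with
$c=\dim M\cdot\operatorname{rank}_{\C[Y^\circ]}C$.

It remains to adjust the grading. The $K_\mu$ act semisimply on $X$, and
any weight vector can be raised by the $E_\alpha$ to a highest weight
vector. The weight $\psi$ of the latter satisfies
$\psi^2=q^{2(w\bullet\lambda)}$ and $\psi^l=q^{l(w\bullet\lambda)}$ for some
$w\in\W$, so $\psi=q^{w\bullet\lambda}$. Hence all weights of $X$ have the
form $q^\nu$ with $\nu\in\lambda+Q$. Split $X$ into submodules according to
the class of $\nu-\text{degree}$ modulo $lQ$, and shift the grading of each
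by a representative of its class.
\end{proof}

A graded module $X$ is finitely generated over the subalgebra generated by
the $F_\alpha$, which is noetherian of finite global dimension
\cite{CK,BG}. A finite graded free resolution shows that
$$\theta(X)=\ch X\cdot\prod_{\beta>0}(1-e^{-\beta})$$
lies in $\ZZ[P]$. Its coefficients express $\ch X$ through Verma
characters. If $X=[X]_\mu$ has degrees in $\mu+Q$, then $\theta(X)$ is
supported on $\Wa\bullet\mu$, by the usual unitriangular relation between
simple and Verma characters.

\begin{Lem}\label{coherent}
For each $\mu\in P$ there is an integer combination $\Theta_\mu$ of
compositions of translation functors, each ending at the central character
$\mu$, with the following properties. If $\mu$ is in the closed alcove of
$\lambda$, then $\Theta_\mu=T_\lambda^\mu$. If
$\theta(X)=\sum_{w\in\Wa}a_we^{w\bullet\lambda}$, then
$\theta(\Theta_\mu X)=\sum_wa_we^{w\bullet\mu}$.
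\end{Lem}
\begin{proof}
This is the usual coherent continuation. The element $\theta(T_\nu^{\nu'}X)$
is the part of $\ch V_{\nu'-\nu}\cdot\theta(X)$ supported on
$\Wa\bullet\nu'$. Let $\nu,\nu'$ lie in the closed alcove. If $\eta$ is a
weight of $V_{\nu'-\nu}$ and $\nu+\eta\in\Wa\bullet\nu'$, then $\eta$ is
extremal and $\nu+\eta$ is conjugate to $\nu'$ under the stabilizer of
$\nu$ \cite[II.7.7]{Ja}. So $T_\lambda^\nu$ replaces $e^{w\bullet\lambda}$ by
$e^{w\bullet\nu}$.

For each reflection $s$ in a wall of the alcove there is a weight $\nu$ in
the closed alcove with stabilizer $\{1,s\}$, because $l$ is odd and a
regular weight exists \cite[II.6.3]{Ja}. Then $T_\nu^\lambda$ replaces
$e^{w\bullet\nu}$ by $e^{w\bullet\lambda}+e^{ws\bullet\lambda}$, so
$\Xi_s=T_\nu^\lambda T_\lambda^\nu-1$ replaces $e^{w\bullet\lambda}$ by
$e^{ws\bullet\lambda}$. Write $\mu=s_1\cdots s_n\bullet\mu_0$ with $\mu_0$ in
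the closed alcove and $n$ minimal, and put
$\Theta_\mu=T_\lambda^{\mu_0}\,\Xi_{s_n}\cdots\Xi_{s_1}$.
\end{proof}

Call a function $\dd$ on $P$ \emph{harmonic} if
$\sum_\nu c_\nu\dd(\mu+\nu)=(\sum_\nu c_\nu)\,\dd(\mu)$ whenever
$\sum c_\nu e^\nu\in\ZZ[P]^\W$. Put
$\delta(\mu)=\frac1R\prod_{\beta>0}\langle\mu,\check\beta\rangle$.

\begin{Lem}\label{harmonic}
The functions $\delta(\mu+\eta)$, $\eta\in P\otimes\mathbb Q$, are
harmonic. An integer valued harmonic function is an integer combination of
those with $\eta\in P$, and so lies in $\frac1R\ZZ[P^*]$.
\end{Lem}
\begin{proof}
The first claim is a polynomial identity in $\eta$, true for $\eta\in P$ by
Weyl's formulas. An integer valued harmonic function is a linear form on
$\ZZ[P]\otimes_{\ZZ[P]^\W}\ZZ=K(\B)$. On this lattice the Euler pairing
$(e^\mu,e^\eta)\mapsto\delta(\mu+\eta+\rho)$ is unimodular \cite[1.6]{KL}.
\end{proof}

\subsection{Proof of the theorem}
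Define $\dd_M(\mu)=\dim\Theta_\mu M\in\ZZ$ for all $\mu\in P$. Take $X$ from
Lemma \ref{spread} and write $\theta(X)=\sum a_we^{w\bullet\lambda}$.
Substitute $e^{t\langle\nu,h\rangle}$ for $e^\nu$, where $h$ is the sum of
the positive coroots. The character of a finitely generated graded
$\C[Y]$-module becomes its Hilbert series. This has a pole of order at most
$\dim Y$ at $t=0$, and the coefficient of $t^{-\dim Y}$ is a fixed positive
multiple of the rank. Put $d=b-\dim Y=\dim\B_\chi$. Lemmas \ref{spread} and
\ref{coherent} give
\begin{equation}\label{leading}
\sum_wa_we^{t\langle w\bullet\mu,h\rangle}=c'\,\dd_M(\mu)\,t^d+O(t^{d+1})
\end{equation}
with $c'>0$ independent of $\mu$. Hence
$$\dd_M(\mu)=\frac1{c'\,d!}\sum_wa_w\langle w\bullet\mu,h\rangle^d$$
is a polynomial of degree at most $\dim\B_\chi$. For $\W$-invariant
$\sum c_\nu e^\nu$ we have
$\sum_\nu c_\nu e^{w\bullet(\mu+\nu)}=(\sum_\nu c_\nu e^\nu)\,e^{w\bullet\mu}$,
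so \eqref{leading} also shows that $\dd_M$ is harmonic. By Lemma
\ref{harmonic} it lies in $\frac1R\ZZ[P^*]$ and is a combination of
translates of $\delta$. As $\delta$ is homogeneous, the polynomial
$\dd^0_M(\nu)=l^{-b}\dd_M(l\nu-\rho)$ is harmonic too. By the same lemma it
only remains to show that $l^b$ divides $\dd_M(l\nu-\rho)$ for $\nu\in P$.

A simple module occurring in $\Theta_{l\nu-\rho}M$ is killed by the
$E_\beta^l$, and has a highest weight $\psi$ with
$\psi(\alpha)^2=q_\alpha^{-2}$ for $\alpha\in\Pi$. So it is a quotient of a
fiber of the Verma module of weight $\psi$, which is free of rank $l^b$
over $\Zm=\C[N^+]$. The fiber at $1\in N^+$ is simple, since up to signs it
is the Steinberg module of $\mathfrak u_q$. The set of points where the
fiber is not simple is closed and $T$-stable, so it would contain $1$ if it
were not empty. Thus all fibers are simple, and our module has dimension
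$l^b$. \hfill$\Box$

\end{document}
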